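\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\U{\mathcal{U}}
\def\CC{\mathcal{C}}
\def\eps{\varepsilon}
\def\wh{\widehat}
\def\dist{\operatorname{dist}}
\def\spec{\operatorname{spec}}

\title[The cost of fast controls on tori]{An uncertainty principle for periodic sets and the cost of fast controls on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an uncertainty principle for periodic open sets, with no geometric control assumption. A function with spectrum in an annulus $\lambda\le|\xi|^2\le\lambda+W$ is controlled by its restriction to such a set, with a constant $Ce^{C\sqrt W}$ independent of $\lambda$. A space-time form of this inequality shows that the Schr\"odinger equation on any flat torus is observable in time $T$ from any nonempty open set at cost $Ce^{C/T}$. This matches Miller's lower bound. The dependence of the exponent on the relative volume of the observed ball is also optimal, up to logarithms, over the class of all flat tori.
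\end{abstract}

\maketitle

\section{Introduction}

This paper uses an uncertainty principle to determine how expensive it is to control the Schr\"odinger equation on a torus in a short time. The two subjects have been linked since Jaffard \cite{jaffard} deduced the controllability of a rectangular plate from Kahane's work on lacunary Fourier series \cite{kahane}.

We write $\|f\|$ for the $L^2$-norm of $f$, $\spec(f)$ for the support of $\wh f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$, and $\U_\delta(E)$ for the open $\delta$-neighborhood of $E$. We say that $f\in L^2(\R^d)$ has \emph{energy width at most $W$} if
$$\spec(f)\subset\{\xi:\lambda\le|\xi|^2\le\lambda+W\}\quad\text{for some }\lambda\in\R.$$
The value $W=\infty$ imposes no restriction.

The Paneah-Logvinenko-Sereda (PLS) theorem, in the sharp form due to Kovrijkine \cite{kov}, controls such a function by its restriction to a relatively dense set, with constant $Ce^{C\sqrt{\lambda+W}}$. Green, Jaye and Mitkovski \cite{gjm} removed the dependence on the radius for annuli of fixed thickness. They observe $f$ on a neighborhood of a set satisfying the geometric control condition (GCC), which asks the set to fill a fixed proportion of every long line segment. A periodic array of small balls misses entire lines, so it fails the GCC. Our first result shows that the radius can still be removed if the annulus is measured by its energy width.

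\begin{thm}\label{annulus}
Let $\omega\subset\R^d$ be a nonempty open set which is invariant under a lattice. There is $C>0$ such that
$$\|f\|\le Ce^{C\sqrt W}\|f\|_{L^2(\omega)}$$
for every $W>0$ and every $f$ of energy width at most $W$.
\end{thm}

All lattices here have full rank. Our main result contains Theorem \ref{annulus}, and allows the restriction on the spectrum to be traded for an average in time. For $T>0$ put
$$\|f\|_{E,T}^2=\frac1{2T}\int_{-T}^T\int_E|e^{it\Delta}f|^2\,dx\,dt,\qquad q=q(T,W)=1+\min\Bigl(\sqrt W,\frac1T\Bigr).$$
Let $K(E;T,W)$ be the least $K\le\infty$ such that $\|f\|\le K\|f\|_{E,T}$ for all $f$ of energy width at most $W$. A lattice is \emph{$\delta$-separated} if its nonzero vectors have length at least $\delta$.

\begin{thm}\label{main}
Let $\Lambda\subset\R^d$ be a $1$-separated lattice of covolume $N$. For all $T>0$ and $W\in(0,\infty]$,
$$\log K(\U_1(\Lambda);T,W)\le C_d\,N^2\log^{p_d}(2+N)\,q(T,W),$$
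where $p_d=2d^2+6d$ and $C_d$ depends only on $d$.
\end{thm}

The proof never counts lattice points on spheres, and exact periodicity is needed only for the explicit constant. A \emph{Bohr set} is a set $\{x\in\R^d:\dist(Ax,\Z^k)<\rho\}$, where $A:\R^d\to\R^k$ is linear and $\rho>0$.

\begin{thm}\label{bohr}
If $\omega$ contains a translate of a Bohr set, then there is $C>0$ such that $\log K(\omega;T,W)\le Cq(T,W)$ for all $T$ and $W$.
\end{thm}

\subsection{Application to the cost of fast controls}

Let $\omega$ be a nonempty open subset of a flat torus $\T=\R^d/\Lambda$. Denote by $\CC(\omega,T)$ the least constant in the observability inequality
$$\|f\|_{L^2(\T)}\le\CC(\omega,T)\,\|e^{it\Delta}f\|_{L^2((0,T)\times\omega)}.$$
By duality, $\CC(\omega,T)$ is the size of the control in $L^2((0,T)\times\omega)$ needed to bring an arbitrary state of norm one to rest.

This constant is always finite, by work of Haraux \cite{haraux}, Jaffard \cite{jaffard} and Komornik \cite{komornik}. See \cite{am,bz} for potentials, and \cite{taufer,gk} for $\R^d$. Its behavior as $T\to0$ was studied by Miller \cite{miller}. He showed that it grows at least like $e^{c/T}$ when $\omega$ is not dense. He also proved a matching upper bound under the GCC, and for products of such sets with a whole manifold.

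For small sets less is known. Tenenbaum and Tucsnak \cite{tt} used number theory to obtain explicit bounds, doubly exponential in $1/T$, for the related boundary problem in a rectangle. Germain, Moyano and Zhu \cite{gmz} estimated the mass of toral eigenfunctions on small balls. The closest result to ours is the recent estimate of Le Balc'h and Yu \cite{ly} for small times and small boxes. To our knowledge, whether Miller's rate holds for a general open set has remained open for every $d\ge2$, even for a small disc in the square torus. We show that it does.

\begin{thm}\label{cost}
For every flat torus and every nonempty open set $\omega$ there is $C>0$ such that
$$\CC(\omega,T)\le Ce^{C/T}\quad\text{for all }T>0.$$
More precisely, suppose that $\Lambda$ is $\delta$-separated and that $\omega$ contains a ball of radius $\delta$. With $N=\delta^{-d}\operatorname{vol}(\T)$,
\begin{equation}\label{explicit}
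\CC(\omega,T)\le\frac1{\sqrt T}\exp\Bigl(C_dN^2\log^{p_d}(2+N)\Bigl(1+\frac{\delta^2}T\Bigr)\Bigr).
\end{equation}
\end{thm}

The same rate follows in the original setting of \cite{haraux,jaffard,komornik}.

\begin{cor}\label{plate}
Let $\omega$ be a nonempty open subset of a box $\Omega\subset\R^d$, and let $0<T\le1$. The Schr\"odinger equation in $\Omega$, with Dirichlet or Neumann conditions, is observable from $(0,T)\times\omega$ with constant $e^{C/T}$. Finite energy solutions of $w_{tt}+\Delta^2w=0$ with $w=\Delta w=0$ on $\partial\Omega$ satisfy
$$\|\Delta w(0)\|+\|w_t(0)\|\le e^{C/T}\|w_t\|_{L^2((0,T)\times\omega)}.$$
Here $C$ depends only on $\Omega$ and $\omega$.
\end{cor}

To describe how sharp (\ref{explicit}) is, put $\kappa(\omega)=\liminf_{T\to0}T\log\CC(\omega,T)$.

\begin{prop}\label{lower}
\begin{enumerate}
\item If $\Lambda=\Z^{d-1}\times N\Z$ with $N\ge4$, and $\omega$ is a ball of radius $1$, then $\kappa(\omega)\ge N^2/128$.
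\item If $\Lambda=2\pi\Z^d$ with $d\ge2$, and $\delta$ is small, then $\kappa(B(0,\delta))\ge c_d\delta^{2-d}$.
\end{enumerate}
\end{prop}

Part (1) is an instance of Miller's bound. It shows that the power $N^2$ in (\ref{explicit}) cannot be lowered. Part (2) shows that on a fixed torus of dimension $d\ge3$ the rate blows up like a power of $1/\delta$. For the heat equation the corresponding rate is only $O(\log^2\delta)$ \cite{ll}. On the square torus (\ref{explicit}) gives $\delta^{2-2d}$ up to logarithms, and we leave this gap open.

\begin{ques}
On the square torus, is $\kappa(B(0,\delta))=\delta^{2-d+o(1)}$ as $\delta\to0$, for each $d\ge2$?
\end{ques}

The scheme of the proof comes from \cite{gjm}. One cuts the spectrum into pieces by convolving with modulated bumps of compact support. Each piece lies in a thin strip, where the PLS theorem applies along lines. Reducing the dimension along closed geodesics is also a familiar idea \cite{am,bz}, and it is closely related to the inductive comb condition of Green and Kleinhenz \cite{gk}. What we add is a way to carry out both steps with exponentially small errors, letting the size of each piece depend on its position.

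\section{A Paneah-Logvinenko-Sereda inequality for cylinders}

From now on $X\lesssim Y$ means $X\le CY$ with $C$ depending only on $d$, unless stated otherwise. A measurable set $S\subset\R$ is \emph{$(L,\gamma)$-thick} if $|S\cap I|\ge\gamma L$ for every interval $I$ of length $L$. Kovrijkine's theorem \cite{kov} provides an absolute constant $C_0$ such that
\begin{equation}\label{kov}
\|h\|_{L^2(\R)}\le(C_0/\gamma)^{C_0(1+Lb)}\|h\|_{L^2(S)}
\end{equation}
whenever $S$ is $(L,\gamma)$-thick and $\spec(h)$ lies in an interval of length $2b$.

The PLS theorem for strips in \cite{gjm} requires thickness on all lines in a given direction. The following variant requires it only on the lines of a cylinder. The price is the constant of the cross-section, computed in one dimension less. When $d=1$ the cross-section is a point, and that constant equals $1$.

\begin{prop}\label{cyl}
Let $e$ be a unit vector, and let $E\subset\R^d$ and $F\subset e^\perp$ be open. Suppose that $\{s:y+se\in E\}$ is $(L,\gamma)$-thick for every $y\in F$. If $g$ has energy width at most $W$, and $\spec(g)\subset\{\xi:|e\cdot(\xi-\xi_0)|\le b\}$, then
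$$\|g\|\le(C_0/\gamma)^{C_0(1+Lb)}K(F;T,W)\,\|g\|_{E,T}.$$
\end{prop}

\begin{proof}
Let $G(y,\eta)$ be the Fourier transform of $g(y+se)$ in $s$. This transform takes $e^{it\Delta}g$ to $e^{-it\eta^2}e^{it\Delta_y}G(\cdot,\eta)$. For almost every $\eta$, the function $G(\cdot,\eta)$ has energy width at most $W$, with $\lambda$ replaced by $\lambda-\eta^2$. We apply the definition of $K(F;T,W)$ to it, square, and integrate in $\eta$. By Plancherel's theorem,
$$\|g\|\le K(F;T,W)\,\|g\|_{F+\R e,\,T}.$$
Now fix $t$. For almost every $y\in F$, the function $s\mapsto(e^{it\Delta}g)(y+se)$ has spectrum in an interval of length $2b$, so (\ref{kov}) applies to it. Integrating the squared inequality in $y$ and $t$ finishes the proof.
\end{proof}

The next lemma supplies a suitable cylinder close to any direction. It is a standard property of best Diophantine approximations.

\begin{lem}\label{lattice}
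Let $\Lambda\subset\R^d$ be a $1$-separated lattice of covolume $N$, let $\nu$ be a unit vector, and let $0<\sigma\le1/2$. There is $m\in\Lambda$ such that
\begin{enumerate}
\item $\dist(m,\R\nu)\le\sigma$ and $1\le|m|\lesssim N\sigma^{1-d}$;
\item the orthogonal projection $\Lambda'$ of $\Lambda$ to $m^\perp$ is a $(\sigma/2)$-separated lattice of covolume $N/|m|$;
\item for every $y\in\U_{\sigma/2}(\Lambda')\subset m^\perp$, the set $\{s:y+sm/|m|\in\U_{1/2}(\Lambda)\}$ is $(|m|,\frac1{2|m|})$-thick.
\end{enumerate}
\end{lem}

\begin{proof}
Minkowski's theorem, applied to a cylinder of radius $\sigma$ about $\R\nu$, gives $v\in\Lambda\setminus\{0\}$ with $\dist(v,\R\nu)\le\sigma$ and $|v\cdot\nu|\lesssim N\sigma^{1-d}$. Since $|v|\ge1$, we have $|v|\le2|v\cdot\nu|$. Let $m$ be a shortest nonzero lattice vector within distance $\sigma$ of $\R\nu$. Then (1) holds. Minimality makes $m$ primitive, so $\Lambda'$ is a lattice of covolume $N/|m|$.

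Suppose that $v'\in\Lambda'$ and $0<|v'|<\sigma/2$. Choose $v=v'+sm\in\Lambda$ with $|s|\le1/2$. Then $\dist(v,\R\nu)<\sigma$ and $0<|v|<\sigma/2+|m|/2<|m|$, contrary to the choice of $m$. This proves (2).

Finally, the line in (3) passes within distance $1/4$ of every point of $v+\Z m$, for some $v\in\Lambda$. It therefore meets $\U_{1/2}(\Lambda)$ in a set containing an $|m|$-periodic family of intervals of length $1/2$.
\end{proof}

\section{Proof of the main results}

Both Theorem \ref{main} and Theorem \ref{bohr} rest on the following localization principle. Its proof follows the frequency decomposition in \cite[Section 3]{gjm}. We work in space-time, and we replace the fixed bump by iterated convolutions of Ehrenpreis type \cite[Chapter 1]{horm}.

Fix an even function $\psi\ge0$ in $C_0^\infty(\R^{1+d})$, supported in the open ball $B(0,1/4)$, with $\int\psi=1$. Fix $a\ge1$ such that $|\wh\psi(\zeta)|\le1/e$ for $|\zeta|\ge a$. Given $T>0$ and a closed set $\Gamma\subset\R^d$, put
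$$\zeta(\xi)=(-T|\xi|^2,\xi),\qquad\Gamma(\xi_0,n)=\{\xi\in\Gamma:|\zeta(\xi)-\zeta(\xi_0)|\le an\}.$$

\begin{thm}\label{glue}
There is a positive integer $n_0=n_0(d)$ with the following property. Let $E\subset\R^d$ be open. Suppose that for each $\xi_0\in\Gamma$ there is an integer $n\in[n_0,Q]$ such that
\begin{equation}\label{local}
\|g\|\le e^{n/2}\|g\|_{E,T/2}\quad\text{whenever }\spec(g)\subset\Gamma(\xi_0,n).
\end{equation}
Then $\|f\|\le e^Q\|f\|_{\U_{1/2}(E),T}$ whenever $\spec(f)\subset\Gamma$.
\end{thm}

\begin{proof}
Define $\varphi_n$ by $\wh{\varphi_n}(\zeta)=\wh\psi(\zeta)\wh\psi(\zeta/n)^n$. It is an even probability density supported in $B(0,1/2)$, so $\wh{\varphi_n}(\zeta)\ge1/2$ for $|\zeta|\le1$. Moreover,
\begin{equation}\label{tails}
|\wh{\varphi_n}|\le|\wh\psi|\text{ everywhere},\qquad|\wh{\varphi_n}(\zeta)|\le e^{-n}|\wh\psi(\zeta)|\text{ for }|\zeta|\ge an.
\end{equation}

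Let $\zeta_j=\zeta(\xi_j)$ run through a maximal $1$-separated subset of $\zeta(\Gamma)$, and let $n_j$ be the integer attached to $\xi_j$. Since $\wh\psi$ decays rapidly, there is $B=B(d)$ with
\begin{equation}\label{overlap}
\sum_j|\wh\psi(\zeta-\zeta_j)|^2\le B\quad\text{for all }\zeta\in\R^{1+d}.
\end{equation}
Define $g_j$ by $\wh{g_j}(\xi)=\wh{\varphi_{n_j}}(\zeta(\xi)-\zeta_j)\wh f(\xi)$. By maximality, $\|f\|^2\le4\sum_j\|g_j\|^2$.

Write $g_j=g_j'+g_j''$, where $\wh{g_j'}$ is the restriction of $\wh{g_j}$ to $\Gamma(\xi_j,n_j)$. We apply (\ref{local}) to $g_j'$ and use $\|g_j''\|_{E,T/2}\le\|g_j''\|$ to obtain
$$\|g_j\|^2\le2e^Q\|g_j\|_{E,T/2}^2+8e^{n_j}\|g_j''\|^2.$$
By (\ref{tails}) and (\ref{overlap}), the error terms satisfy
$$\sum_je^{n_j}\|g_j''\|^2\le Be^{-n_0}\|f\|^2.$$

For the main terms, write $z=(s,x)$ and $u(z)=e^{isT\Delta}f(x)$. Then $e^{isT\Delta}g_j(x)$ is the convolution of $u$ with $e^{iz\cdot\zeta_j}\varphi_{n_j}(z)$. On $[-\frac12,\frac12]\times E$, this convolution does not change if $u$ is replaced by $v=u\mathbf 1_{[-1,1]\times\U_{1/2}(E)}$. Plancherel's theorem in $\R^{1+d}$, with (\ref{tails}) and (\ref{overlap}), gives
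$$\sum_j\|g_j\|_{E,T/2}^2\le B\|v\|_{L^2(\R^{1+d})}^2=2B\|f\|_{\U_{1/2}(E),T}^2.$$
Altogether,
$$\|f\|^2\le16Be^Q\|f\|_{\U_{1/2}(E),T}^2+32Be^{-n_0}\|f\|^2.$$
Choose $n_0$ with $e^{n_0}\ge64B$. The last term can then be absorbed on the left, and $32Be^Q\le e^{2Q}$.
\end{proof}

From now on $\Gamma=\{\xi:\lambda\le|\xi|^2\le\lambda+W\}$, with $\Gamma=\R^d$ if $W=\infty$. We record the shape of its pieces. Let $\xi_0=R\nu\in\Gamma$, where $R\ge0$ and $|\nu|=1$, and let $n\ge q$. Every $\xi\in\Gamma(\xi_0,n)$ satisfies $|\xi-\xi_0|\le an$ and
$$\bigl||\xi|^2-|\xi_0|^2\bigr|\le\min(W,an/T)\le anq.$$
Together with the identity $2\xi_0\cdot(\xi-\xi_0)=|\xi|^2-|\xi_0|^2-|\xi-\xi_0|^2$, this yields
\begin{align}
R\,|\nu\cdot(\xi-\xi_0)|&\lesssim n^2,\label{flat}\\
|\xi-\xi_0|&\lesssim R+\sqrt{nq}.\label{small}
\end{align}
We use (\ref{flat}) far from the origin and (\ref{small}) near it. The square root in (\ref{small}) plays the same role as in the method of Lebeau and Robbiano \cite{lr}.

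\begin{proof}[Proof of Theorem \ref{main}]
We argue by induction on $d$. For $d=0$ we have $K=1$. Let $d\ge1$ and $p=p_{d-1}$. Minkowski's theorem gives $N\gtrsim1$. After replacing $\Lambda$ by $k\Lambda$ for an integer $k=k(d)$, we may assume that $\ell=\log N$ exceeds any prescribed constant depending on $d$. Put
$$E=\U_{1/2}(\Lambda),\qquad\sigma=\ell^{-2},\qquad P=N^2\ell^{p+4d}q,\qquad Q=\lceil\ell^4P\rceil.$$
Since $p_d=p+4d+4$, it suffices to verify the hypothesis of Theorem \ref{glue}.

Fix $\xi_0=R\nu\in\Gamma$, with $\nu$ arbitrary if $R=0$. Take $m$ and $\Lambda'$ from Lemma \ref{lattice}, and put $n_1=\lceil P/|m|^2\rceil$. Since $1\le|m|\lesssim N\ell^{2d-2}$,
\begin{equation}\label{sizes}
\ell^4q\lesssim n_1\le Q\quad\text{and}\quad|m|^2n_1\lesssim P.
\end{equation}
In particular, $n_1\ge\max(n_0,q)$.

Let $r=\sigma/2$ and $F=\U_r(\Lambda')$. The lattice $r^{-1}\Lambda'$ is $1$-separated, and its covolume is comparable to $N\ell^{2d-2}/|m|$. Also $q(T/(2r^2),r^2W)\le q$. Rescaling and using the induction hypothesis, we get
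\begin{align*}
\log K(F;T/2,W)&=\log K\bigl(\U_1(r^{-1}\Lambda');T/(2r^2),r^2W\bigr)\\
&\lesssim\frac{N^2\ell^{4d-4}}{|m|^2}\,\ell^pq\le\ell^{-4}n_1.
\end{align*}
We apply Proposition \ref{cyl} with $e=m/|m|$, $L=|m|$ and $\gamma=1/(2|m|)$, noting that $\log(C_0/\gamma)\lesssim\ell\lesssim\ell^{-3}n_1$. It gives
\begin{equation}\label{key}
\|g\|\le\exp\bigl(C\ell b+C\ell^{-3}n_1\bigr)\|g\|_{E,T/2}
\end{equation}
whenever $\spec(g)\subset\Gamma\cap\{\xi:|m\cdot(\xi-\xi_0)|\le b\}$, with $C=C(d)$.

\emph{Case 1: $R\ge\ell^2|m|n_1$.} Take $n=n_1$. By (\ref{flat}), on $\Gamma(\xi_0,n)$ we have
$$|m\cdot(\xi-\xi_0)|\le|m|\,|\nu\cdot(\xi-\xi_0)|+\sigma|\xi-\xi_0|\lesssim\frac{|m|n^2}R+\sigma n\lesssim\ell^{-2}n.$$

\emph{Case 2: $R<\ell^2|m|n_1$.} Take $n=Q$. By (\ref{sizes}), $|m|R\lesssim\ell^2P$ and $|m|^2q\lesssim\ell^{-4}P$. By (\ref{small}), on $\Gamma(\xi_0,n)$ we have
$$|m\cdot(\xi-\xi_0)|\lesssim|m|R+\sqrt{n|m|^2q}\lesssim\ell^2P\le\ell^{-2}n.$$

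In both cases (\ref{key}) applies with $b\lesssim\ell^{-2}n$, and its exponent is $O(n/\ell)$. For $\ell$ large this is at most $n/2$, which proves (\ref{local}).
\end{proof}

To deduce Theorem \ref{annulus}, translate and dilate so that $\omega\supset\U_1(\Lambda)$ for a $1$-separated lattice $\Lambda$. Apply Theorem \ref{main}, bound $q$ by $1+\sqrt W$, and let $T\to0$.

\begin{proof}[Proof of Theorem \ref{bohr}]
We again use induction on $d$, and now allow constants to depend on $\omega$. Put $S_\rho=\{x:\dist(Ax,\Z^k)<\rho\}$. A fixed dilation changes $q$ by a bounded factor. So we may assume that $\omega=S_\rho$, and that $\U_{1/2}(E)\subset\omega$ for $E=S_{\rho/2}$.

Let $e$ be a unit vector. The set $\{s:se\in S_{\rho/8}\}$ has bounded gaps, by the uniform recurrence of linear flows on a torus. Hence $\{s:se\in S_{\rho/4}\}$ is thick. The cross-section $F=S_{\rho/4}\cap e^\perp$ is a Bohr set in $e^\perp$, and $F+S_{\rho/4}\subset E$. Proposition \ref{cyl} and the induction hypothesis therefore give $C_e\ge1$ such that
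$$\|g\|\le\exp\bigl(C_e(b+q)\bigr)\|g\|_{E,T/2}$$
whenever $\spec(g)\subset\Gamma\cap\{\xi:|e\cdot(\xi-\xi_0)|\le b\}$.

Cover the unit sphere by finitely many of the balls $B(e,1/(8aC_e))$. Let $C_*$ be the largest of the corresponding $C_e$, and put $n_1=n_0+\lceil8C_*q\rceil$. Given $\xi_0=R\nu\in\Gamma$, choose one of these balls containing $\nu$. By (\ref{flat}), on $\Gamma(\xi_0,n_1)$ we may take $b=n_1/(8C_e)+O(n_1^2/R)$. Thus (\ref{local}) holds with $n=n_1$ once $R$ exceeds a fixed multiple of $q$.

For the remaining $R$, take $n=\lceil Mq\rceil$ with $M$ large. By (\ref{small}) we may take $b\lesssim\sqrt M\,q$, so (\ref{local}) holds again. Theorem \ref{glue} now applies with $Q\lesssim q$.
\end{proof}

\section{The cost of fast controls}

We now transfer Theorem \ref{main} to tori and boxes, and then prove the lower bounds.

\begin{proof}[Proof of Theorem \ref{cost}]
It suffices to prove (\ref{explicit}). The quantity $\sqrt T\,\CC(\omega,T)$ is invariant under parabolic scaling. So we may assume that $\delta=1$ and that $\omega$ is the image of $\U_1(\Lambda)$.

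Let $f$ be a trigonometric polynomial on $\T$. Take a Schwartz function $\chi$ with $\|\chi\|=1$, and put $\chi_\eps(x)=\eps^{d/2}\chi(\eps x)$. The identity
$$e^{it\Delta}(\chi_\eps e^{i\xi\cdot x})=e^{i\xi\cdot x-it|\xi|^2}(e^{it\Delta}\chi_\eps)(x-2t\xi)$$
shows that $e^{it\Delta}(\chi_\eps f)-\chi_\eps e^{it\Delta}f\to0$ in $L^2(\R^d)$ as $\eps\to0$, uniformly for bounded $t$. For every bounded periodic function $h$, the integral $\int|\chi_\eps|^2h$ tends to the mean of $h$. We apply Theorem \ref{main} to $\chi_\eps f$, with time $T/2$ and $W=\infty$, and let $\eps\to0$. The result is
$$\|f\|_{L^2(\T)}^2\le K(\U_1(\Lambda);T/2,\infty)^2\,\frac1T\int_{-T/2}^{T/2}\int_\omega|e^{it\Delta}f|^2\,dx\,dt.$$
Density and a translation in time give (\ref{explicit}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{plate}]
Odd or even reflection turns a solution in $\Omega$ into a solution on a torus. This proves the statement for the Schr\"odinger equation.

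For the plate, odd reflection gives $w_t=e^{it\Delta}f_++e^{-it\Delta}f_-$. The functions $f_\pm$ have mean zero, and $\|f_+\|+\|f_-\|$ is comparable to $\|\Delta w(0)\|+\|w_t(0)\|$. In this proof constants depend on $\Omega$ and $\omega$.

Choose $B(x_0,2\delta)\subset\omega$, and put $\mu_0=\max(\delta^{-1},T^{-1/2})$. For $\mu=2^j\mu_0$ with $j\ge0$, consider the space-time multipliers
$$M_\mu(\tau,\xi)=\mu^{-2}(|\xi|^2-\tau)\,\wh\psi(\tau/\mu^2,\xi/\mu).$$
They annihilate $e^{-it\Delta}f_-$, and their kernels are supported in $\{|t|\le T/4,\ |x|\le\delta\}$. They are parabolic dilates of one Schwartz function vanishing at the origin, so $\sum_\mu|M_\mu|^2\lesssim1$. If $\xi\ne0$ is a frequency of the torus, then the least $\mu\ge|\xi|$ in our sequence satisfies $M_\mu(-|\xi|^2,\xi)\ge|\xi|^2/\mu^2\gtrsim\mu_0^{-2}$.

Apply Theorem \ref{cost} to each Schr\"odinger solution $M_\mu(D_t,D_x)w_t$ on $(T/4,3T/4)\times B(x_0,\delta)$. On this set it depends only on the restriction of $w_t$ to $(0,T)\times\omega$. Summing squares and using Plancherel's theorem, we get
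$$\mu_0^{-2}\|f_+\|\lesssim e^{C/T}\|w_t\|_{L^2((0,T)\times\omega)}.$$
Replacing $\tau$ by $-\tau$ gives the same bound for $f_-$. Finally, $\mu_0^2\lesssim e^{1/T}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
(1) There is a point $x_0$ at distance at least $N/2-1\ge N/4$ from $\omega$. Let $f$ be the periodization of $e^{-|x-x_0|^2/(4T)}$, so that $\|f\|\gtrsim T^{d/4}$. For $0\le t\le T$, the evolution of this Gaussian has modulus at most $e^{-|x-x_0|^2/(8T)}$. Summing over $\Lambda$ gives $\kappa(\omega)\ge(N/4)^2/8$.

(2) We count Taylor coefficients, as is done for eigenfunctions in \cite{gmz}. Let $\eps=\eps(d)$ be small, and suppose that $\delta^d\le\eps$. For small $T$ put
$$R=\eps\delta^{1-d}/T,\qquad M=\lceil e^2R\delta\rceil,\qquad M'=\lceil e^2R^2T\rceil\ge M.$$
On the solutions $u=\sum_{n\in\Z^d,\,|n|\le R}c_ne^{i(n\cdot x-|n|^2t)}$ we impose the conditions
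$$\partial_t^k\partial_x^\alpha u(0,0)=0\quad\text{for }k<2M',\ |\alpha|<M,\ \alpha_d\le1.$$
There are at most $4M'M^{d-1}\lesssim\eps R^d$ of them. For $\eps$ small, they have a solution with $\sum|c_n|^2=1$. The equation $\partial_d^2u=-i\partial_tu-\sum_{j<d}\partial_j^2u$ then shows that $\partial_t^k\partial_x^\alpha u(0,0)=0$ for all $k<M'$ and $|\alpha|<M$.

Replace $e^{in\cdot x}$ and $e^{-i|n|^2t}$ by their Taylor polynomials of degrees $M-1$ and $M'-1$. This replaces $u$ by zero. On $(0,T)\times B(0,\delta)$, the two remainders are at most $(R\delta)^M/M!\le e^{-M}$ and $(R^2T)^{M'}/M'!\le e^{-M}$. Hence
$$|u|\le3e^{-M}\sum|c_n|\lesssim R^{d/2}e^{-M}$$
on that set. Letting $T\to0$ gives $\kappa(B(0,\delta))\ge\lim TM=e^2\eps\delta^{2-d}$.
\end{proof}

\end{document}
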